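\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\AM}{\operatorname{AM}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{pl}[prop]{Problem}

\begin{document}
\title[The Calabi flow on K\"ahler threefolds]{Partial regularity and extension of the Calabi flow on K\"ahler threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Fix a compact connected K\"ahler manifold $(M,\omega)$ of complex dimension $n\geq 2$. The K\"ahler metrics in the class $[\omega]$ are the positive forms
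\[
\omega_\varphi=\omega+\ddb\varphi=\sqrt{-1}g_{i\bar j}\,dz^i\wedge d\bar z^j .
\]
Write $\omega_\varphi^n=e^{F}\omega^n$ and $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. The Ricci form and the scalar curvature of $\omega_\varphi$ are then
\[
\Ric(\omega_\varphi)=\Ric(\omega)-\ddb F,\qquad R_\varphi=\tr_{\omega_\varphi}\Ric(\omega)-\Delta F,
\]
and the mean value $\underline R$ of $R_\varphi$ does not depend on $\varphi$. To look for extremal metrics, Calabi \cite{Calabi} proposed the fourth order parabolic equation
\begin{equation}\label{flow}
\frac{\partial\varphi}{\partial t}=R_\varphi-\underline R,\qquad \varphi(0)=\varphi_0 .
\end{equation}
It decreases the Calabi energy, the squared $L^2$ norm of $R_\varphi-\underline R$. On Riemann surfaces its solutions are global and converge \cite{Chr}. In higher dimensions the subject has been guided by two questions of X. Chen, both recorded by He in \cite{He}.

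\begin{conj}[X. Chen]\label{conj}
Every smooth K\"ahler metric on a compact manifold evolves smoothly under \eqref{flow} for all positive time.
\end{conj}

\begin{pl}[X. Chen]\label{prob}
Does \eqref{flow} have a solution when the initial K\"ahler metric is only in $L^\infty$?
\end{pl}

Regarding Problem \ref{prob}, Chen--He \cite{CH} started the flow from $C^{1,\alpha}$ metrics, and He \cite{He} from metrics that are $C^\alpha$ close to a smooth one. He--Zeng \cite{HZ} treated continuous metrics and a small $L^\infty$ neighborhood of a smooth metric. Regarding Conjecture \ref{conj}, a solution extends if its Ricci curvature is bounded \cite{CH}, if its scalar curvature is bounded \cite{CC}, or if its scalar curvature is bounded in $L^q$ for some $q>n$ \cite{LZZ}; see also \cite{LZ}. On surfaces it is enough to bound the metric in $L^\infty$ \cite{He}, or its Sobolev constant \cite{LWZ}. In the opposite direction, the recent preprint \cite{OAI} constructs a finite time singularity on $\mathbb{CP}^{10}$. A global weak solution always exists. It was constructed by Streets \cite{St1,St2} and studied further by Berman--Darvas--Lu \cite{BDL}, but its construction gives only a path of finite energy potentials.

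This paper concerns $n=3$, the first dimension in which the Calabi energy is supercritical. We prove that \emph{on every compact K\"ahler threefold, the weak Calabi flow from any $L^\infty$ K\"ahler metric is a smooth solution of \eqref{flow} outside a closed set of times of Hausdorff dimension at most $1/2$} (see Theorem \ref{T1}). No smallness, symmetry, curvature bound or stability is assumed, and of the initial metric we use only an $L^p$ bound on its volume form. So in dimension three both of Chen's questions have a positive answer away from a null set of times, and the flow has a canonical, almost always smooth, continuation through any singularity it may form. We also prove that a smooth flow on a threefold extends as long as its Calabi energy is H\"older continuous in time with an exponent greater than $1/2$ (see Theorem \ref{T2}).

The first result is a counterpart of the structure theorem of Leray \cite{Leray} and Scheffer \cite{Scheffer} for the three-dimensional Navier--Stokes equations. The exponent is the one predicted by scaling: an event of size $\lambda$ takes time $\lambda^4$ and costs Calabi energy $\lambda^{2n-4}=\lambda^2$. We do not prove that the exceptional set is empty, so Conjecture \ref{conj} itself remains open for $n=3$.

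The estimate of \cite{LZZ} needs $R_\varphi\in L^q$ with $q>3$, while the flow supplies $q=2$. We close this gap by trading regularity in time for integrability in space. Suppose the Calabi energy drops by at most $h^\beta$ in time $h$. Convexity of the K-energy then places $R_\varphi-\underline R$ within $h^{\beta/2}$, in $L^2$, of $h^{-1}$ times the initial velocity of a geodesic. A maximum principle shows that such a velocity cannot have a tall thin peak. Using both facts for all $h$ gives $R_\varphi\in L^q$ for $q<n(2+\beta)/(n-\beta)$, and for $n=3$ this is enough when $\beta>1/2$. Finally, a monotone function is H\"older of order $\beta$ outside a set of dimension at most $\beta$.

Several ingredients are borrowed. The regularity of a single minimizing movement step is due to Li--Wang \cite{LW}; see also Hisamoto \cite{His}. Our maximum principle uses an auxiliary Monge--Amp\`ere equation, as in the stability estimates of Ko{\l}odziej \cite{Kol2} and Guedj--Lu--Zeriahi \cite{GLZ}. It requires an $L^p$ bound on the volume form, which we carry along the discrete flow by the flow interchange method of Matthes--McCann--Savar\'e \cite{MMS}. The convexity needed for that method goes back to a computation of Bedford--Burns \cite{BeBu}.

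\section{Global solution for $L^\infty$ initial metrics}
We begin by recalling the weak flow. For a K\"ahler potential $\varphi$ put
\[
\mu_\varphi=\frac{\omega_\varphi^n}{\int_M\omega^n},\qquad S_\varphi=R_\varphi-\underline R,\qquad \cC(\varphi)=\|S_\varphi\|_\varphi^2,
\]
where $(\cdot,\cdot)_\varphi$ and $\|\cdot\|_\varphi$ are the inner product and norm of $L^2(\mu_\varphi)$. Other $L^q$ norms are taken with respect to $\mu_0$ unless a measure is indicated. Let $\cH$ be the space of smooth K\"ahler potentials, with the Mabuchi distance $d$ induced by these norms. Its completion is a CAT(0) space $\cE^2$ which contains the bounded $\omega$-plurisubharmonic functions, and uniform convergence implies convergence in $d$ \cite{Darvas}. The K-energy $K$ and the Aubin--Mabuchi energy $\AM$ vanish at $0$ and have differentials
\[
DK_\varphi(f)=-(S_\varphi,f)_\varphi,\qquad D\!\AM_\varphi(f)=(1,f)_\varphi .
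\]
By \cite{BDL}, $K$ extends to a convex lower semicontinuous functional on $\cE^2$, and every point of $\cE^2$ is a limit of smooth potentials along which $K$ converges.

For $\tau>0$ let $J_\tau\varphi$ be the unique minimizer of $K+d(\cdot,\varphi)^2/2\tau$. The maps $J_\tau$ are $1$-Lipschitz, and the \emph{weak Calabi flow} is
\begin{equation}\label{weak}
\varphi(t)=\lim_{k\to\infty}(J_{t/k})^k\varphi_0,
\end{equation}
where the limit is locally uniform in $t$ \cite{Mayer,St1,BDL}. It is a continuous semigroup of $1$-Lipschitz maps of $\cE^2$. For smooth $\varphi_0$ it agrees with the smooth solution of \eqref{flow} as long as that solution exists \cite{St2}, \cite[Proposition 6.1]{BDL}.

\begin{theo}\label{T1}
Let $(M,\omega)$ be a compact K\"ahler threefold. Let $\varphi_0$ be a bounded $\omega$-plurisubharmonic function with $\omega_{\varphi_0}^3=f_0\,\omega^3$, where $f_0\in L^p$ for some $p>1$, and let $\varphi(t)$ be its weak Calabi flow.
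\begin{enumerate}
\item[(i)] There is a relatively closed set $\Sigma\subset(0,\infty)$ of Hausdorff dimension at most $1/2$ such that, on $M\times((0,\infty)\setminus\Sigma)$, the function $\varphi$ is smooth, $\omega_\varphi>0$, and $\partial_t\varphi=R_\varphi-\underline R$.
\item[(ii)] Given $\beta\in(1/2,1]$ and $T,\varepsilon>0$, there are intervals $I_i$ with $\sum_i|I_i|^\beta\leq\varepsilon$ such that
\[
C^{-1}\omega\leq\omega_{\varphi(t)}\leq C\omega,\qquad \|\omega_{\varphi(t)}\|_{C^\alpha}\leq C
\qquad\text{for } t\in[0,T]\setminus\textstyle\bigcup_iI_i .
\]
The constants $C$ and $\alpha\in(0,1)$ depend only on $M,\omega,p,\|f_0\|_{L^p},\beta,T$ and $\varepsilon$.
\end{enumerate}
\end{theo}

The hypothesis holds whenever $0\leq\omega_{\varphi_0}\leq C\omega$. It therefore covers all $L^\infty$ K\"ahler metrics and all $C^{1,1}$ potentials, including degenerate ones. For smooth $\varphi_0$, the theorem describes the flow beyond its first singular time, if there is one.

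We will prove estimates for the discrete flow $J_\tau^k\varphi_0$ that are independent of $\tau$. Until the proof of the theorem itself, $n\geq2$ is arbitrary. Let $\cH'$ be the set of K\"ahler potentials of class $C^{4,1/2}$. We need four groups of known facts.

\smallskip
(A) \emph{Geodesics.} For $\psi,\varphi\in\cH'$, the geodesic $\phi_t$ from $\phi_0=\psi$ to $\phi_1=\varphi$ is the upper envelope of the subgeodesics lying below these endpoints. It is convex in $t$ and of class $C^{1,1}$ \cite{Chen,CTW}. Denote its initial velocity by $\ell_\psi\varphi$. Then
\begin{gather}
\inf(\varphi-\psi)\leq\ell_\psi\varphi\leq\varphi-\psi,\label{G0}\\
\|\ell_\psi\varphi\|_\psi=d(\psi,\varphi),\qquad (1,\ell_\psi\varphi)_\psi=\AM(\varphi)-\AM(\psi),\label{G1}\\
(\ell_\psi\varphi)_*\mu_\psi=(-\ell_\varphi\psi)_*\mu_\varphi,\label{G2}\\
K(\varphi)\geq K(\psi)-(S_\psi,\ell_\psi\varphi)_\psi,\label{G3}\\
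\|\ell_\psi\varphi-\ell_\psi\varphi'\|_\psi\leq d(\varphi,\varphi')\qquad(\varphi'\in\cH').\label{G4}
\end{gather}
For smooth endpoints, \eqref{G0} and \eqref{G1} are standard \cite{Chen}. The equality of distributions \eqref{G2} is due to Berndtsson \cite{Bern}, and \eqref{G3} is \cite[Lemma 3.5]{BB} combined with convexity of $K$. Inequality \eqref{G4} follows from the first variation of distance and nonpositive curvature \cite{CalChen}; see the proof of \cite[Proposition 2.3]{LW}.

By \cite[Lemma 2.2]{LW}, $\ell_\psi\varphi$ is uniformly Lipschitz when the endpoints are bounded in $C^{3,\alpha}$ and their metrics have a positive lower bound. It converges uniformly when, in addition, the endpoints converge in $C^4$ and stay bounded in $C^{4,1/2}$. This extends the statements above from $\cH$ to $\cH'$.

\smallskip
(B) \emph{One step of the flow} \cite[Theorem 2.1]{LW}. For $\varphi\in\cH$ with $\AM(\varphi)=0$ and $\tau>0$, there is $\psi\in\cH'$ with
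\begin{equation}\label{step}
\ell_\psi\varphi=-\tau S_\psi .
\end{equation}

(C) \emph{The elliptic estimate} \cite[Theorem 1.1]{LZZ}, which refines \cite{CC}. Let $q>n$ and $\psi\in\cH$, and suppose that $\int F\,d\mu_\psi$ and $\|R_\psi\|_{L^q(\mu_\psi)}$ are at most $N$. Then
\[
C^{-1}\omega\leq\omega_\psi\leq C\omega,\qquad \|F\|_{W^{2,q}}+\|\psi-\sup\psi\|_{C^{2,\alpha}}\leq C,
\]
with $C$ and $\alpha\in(0,1)$ depending only on $M,\omega,q,N$. By approximation in $C^4$ this also holds on $\cH'$.

\smallskip
(D) \emph{The Monge--Amp\`ere equation} \cite{Yau,Kol1,Kol2}. Let $q>1$ and let $f\in L^q$ be a probability density. The equation $\omega_w^n=f\omega^n$ has a bounded solution, unique up to a constant, whose oscillation is controlled by $\|f\|_{L^q}$. It lies in $\cH$ if $f$ is smooth and positive. Convergence of the densities in $L^q$ implies uniform convergence of the normalized solutions.

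\smallskip
Our first task is to control the volume form. Fix $0<\theta<1/(n+1)$, and then fix $A>0$ so large that
\[
\sigma=\theta\,(A\omega+\Ric(\omega))
\]
is a K\"ahler metric with bisectional curvature at most $1$. For $\varphi\in\cH'$ set
\[
u=\theta(F-A\varphi),\qquad v=e^u,\qquad E(\varphi)=\int_Mv\,d\mu_\varphi .
\]
The differential of $E$ is
\[
DE_\varphi(f)=\int_M f\,\big((1+\theta)\Delta v-\theta Av\big)\,d\mu_\varphi .
\]
Write $\cH_\Lambda=\{\varphi\in\cH':\AM(\varphi)=0,\ E(\varphi)\leq\Lambda\}$.

\begin{lem}\label{LE}
{\rm(a)} On $\cH_\Lambda$, the quantities $\|e^F\|_{L^{1+\theta}}$, $\|\varphi\|_{L^\infty}$, $\int F\,d\mu_\varphi$ and $|K(\varphi)|$ are bounded in terms of $M,\omega,\theta,A,\Lambda$.

{\rm(b)} There is $C_0=C_0(M,\omega,\theta,A)>0$ such that $DE_\varphi(S_\varphi)\leq C_0E(\varphi)$ for all $\varphi\in\cH'$.

{\rm(c)} For $\psi,\varphi\in\cH'$ we have $E(\varphi)\geq E(\psi)+DE_\psi(\ell_\psi\varphi)$.
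\end{lem}

\begin{proof}
(a) When $\AM(\varphi)=0$, the inequality $I-J\geq J/n$ between Aubin's functionals reads $-\int\varphi\,d\mu_\varphi\geq\frac1n\int\varphi\,d\mu_0$. Since $\int F\,d\mu_\varphi\geq0$, Jensen's inequality gives
\[
\log E\geq-\theta A\int_M\varphi\,d\mu_\varphi\geq\frac{\theta A}{n}(\sup\varphi-C).
\]
So $\sup\varphi$ is bounded above, and so is $\int e^{(1+\theta)F}d\mu_0\leq e^{\theta A\sup\varphi}E$. Now (D) bounds $\varphi$, because $\inf\varphi\leq0\leq\sup\varphi$. The entropy $\int F\,d\mu_\varphi$ is bounded as well, and it differs from $K$ by at most $C\|\varphi\|_{L^\infty}$.

(b) By approximation we may assume that $\varphi$ is smooth. We compute in a unitary frame of $\omega_\varphi$, write $\Ric=\Ric(\omega_\varphi)$, and identify real $(1,1)$-forms with Hermitian matrices, with pointwise inner product $\langle\cdot,\cdot\rangle$. Abbreviate $[a]=\int av\,d\mu_\varphi$, and put
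\[
U=(u_{i\bar j}),\quad P=(u_iu_{\bar j}),\quad \rho=\theta(\Ric+A\omega_\varphi),\quad s=\tr\sigma,\quad r=\tr\rho .
\]
Then $U=\sigma-\rho$, $\Delta u=s-r$, and $(v_{i\bar j})=v(U+P)$. For a closed $(1,1)$-form $\zeta$ we have $\int\ddb v\wedge\zeta\wedge\omega_\varphi^{n-2}=0$, that is,
\begin{equation}\label{closed}
\int_M\tr\zeta\;\Delta v\,d\mu_\varphi=[\langle\zeta,U+P\rangle].
\end{equation}
The Bochner formula with weight $e^{-u}$ states that, for real $\eta$,
\[
\int_M\big(|\eta_{ij}|^2+(R_{i\bar j}+u_{i\bar j})\eta_j\eta_{\bar i}\big)e^{-u}d\mu_\varphi=\int_M|\Delta\eta-u_i\eta_{\bar i}|^2e^{-u}d\mu_\varphi .
\]
For $\eta=v$ we have $\Delta\eta-u_i\eta_{\bar i}=v\Delta u$, and so
\begin{equation}\label{boch}
[\langle\Ric+U,P\rangle]\leq[(\Delta u)^2].
\end{equation}

Next let $\iota_i$ and $\iota_{ij}=\iota_{ji}$ be the first and second covariant derivatives of the identity map $(M,\omega_\varphi)\to(M,\sigma)$. The Chern--Lu formula \cite{Lu} and the curvature bound for $\sigma$ give
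\[
\Delta s\geq|\iota_{ij}|^2+\langle\Ric,\sigma\rangle-s^2 .
\]
We bound the first term on the right from below by expanding a square:
\[
0\leq|\iota_{ij}+u_i\iota_j+u_j\iota_i|^2=|\iota_{ij}|^2+4\re(s_iu_{\bar i})+2s|\partial u|^2+2\langle\sigma,P\rangle .
\]
Put $Y=\int s\,\Delta v\,d\mu_\varphi$. Integration by parts gives $[\Delta s]=Y$ and $[s_iu_{\bar i}]=-Y$. Hence
\[
[\langle\Ric,\sigma\rangle]\leq-3Y+[\,2s|\partial u|^2+2\langle\sigma,P\rangle+s^2\,].
\]
We have $Y=[s\Delta u+s|\partial u|^2]$, and also $Y=[\langle\sigma,U+P\rangle]$ by \eqref{closed}. Using the first expression twice and the second once, we get
\begin{equation}\label{chernlu}
[\langle\Ric+U,\sigma\rangle-\langle\sigma,P\rangle]\leq[s^2-2s\Delta u].
\end{equation}
Add \eqref{boch} and \eqref{chernlu}, substitute $U=\sigma-\rho$ on the left, and discard the term $|\sigma|^2$. The result is
\[
[\langle\Ric-\rho,\sigma+P\rangle]\leq[(s-\Delta u)^2]=[r^2].
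\]
Let $\kappa=\theta/(1-\theta)$, so that $\kappa<1/n$ and $\Ric-\rho=\kappa^{-1}\rho-A\omega_\varphi$. Since $\int\Delta v\,d\mu_\varphi=0$, we have $[\tr(\sigma+P)]=[s-\Delta u]=[r]$. Therefore
\[
[\langle\rho,\sigma+P\rangle]\leq\kappa\,[r^2+Ar].
\]
Finally $\theta S_\varphi=r-\theta(nA+\underline R)$ and $|\rho|^2\geq r^2/n$. By \eqref{closed} with $\zeta=\rho$,
\[
\theta\int_MS_\varphi\Delta v\,d\mu_\varphi=[\langle\rho,\sigma+P\rangle-|\rho|^2]\leq\Big[-\Big(\frac1n-\kappa\Big)r^2+\kappa Ar\Big].
\]
Thus $DE_\varphi(S_\varphi)\leq[-cr^2+C|r|+C]\leq C_0E(\varphi)$ for some $c>0$.

(c) By (A) we may assume that $\psi$ and $\varphi$ are smooth. In this part, constants may depend on them. Chen's $\epsilon$-geodesic \cite{Chen} is a smooth path $\phi_t$ in $\cH$ from $\psi$ to $\varphi$ such that, with $f=\dot\phi$,
\[
c:=\dot f-|\partial f|^2=\epsilon e^{-F}.
\]
The quantities $|\phi|$, $|\partial\phi|_\omega$, $\tr_\omega\omega_\phi$ and $\ddot\phi$ are bounded independently of $\epsilon$, and $\dot\phi_0\to\ell_\psi\varphi$ uniformly as $\epsilon\to0$.

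Raise indices with $\omega_\phi$ and let $X=\partial_t-f^i\partial_i$. For any smooth function $a$,
\[
\frac{d}{dt}\int_Ma\,d\mu_\phi=\int_MXa\,d\mu_\phi=\int_M\bar Xa\,d\mu_\phi .
\]
Direct differentiation gives $\bar Xf^i=c^i$. So $\bar XXa=La-c^ia_i$, where
\[
La=\ddot a-f^i\dot a_i-f^{\bar j}\dot a_{\bar j}+f^if^{\bar j}a_{i\bar j}.
\]
Locally $u=\theta(\log\det g-A\Phi)+\chi$. Here $g$ is the matrix of $\omega_\phi$, the function $\Phi$ is $\phi$ plus a local potential of $\omega$, and $\chi$ is a local potential of $\sigma$ that does not depend on $t$. We have $L\Phi=c$ and $L\chi\geq0$. By the Bochner formula for $\Delta|\partial f|^2$,
\[
L\log\det g=\Delta\dot f-|f_{i\bar j}|^2-2\re\big(f^i(\Delta f)_i\big)-R_{i\bar j}f^if^{\bar j}=\Delta c+|f_{ij}|^2 .
\]
Hence $Lu\geq\theta(\Delta c-Ac)$, and
\begin{align*}
\frac{d^2}{dt^2}E(\phi)&=\int_M\big(|Xu|^2+Lu-\re(c^iu_i)\big)v\,d\mu_\phi\\
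&\geq-\int_M\big((1+\theta)\re(c^iu_i)+\theta Ac\big)v\,d\mu_\phi .
\end{align*}
Since $c^i=-c\,(u^i/\theta+A\phi^i)$, completing the square gives $-\re(c^iu_i)\geq-Cc|\partial\phi|^2$. The uniform bounds give $1+|\partial\phi|^2\leq Ce^{-F}$, $v\leq Ce^{\theta F}$ and $c\leq C$. As $c\,d\mu_\phi=\epsilon\,d\mu_0$, we obtain
\[
\frac{d^2}{dt^2}E(\phi)\geq-C\int_M\epsilon\,e^{(\theta-1)F}d\mu_0=-C\epsilon^\theta\int_Mc^{1-\theta}d\mu_0\geq-C\epsilon^\theta .
\]
Integrate twice in $t$ and let $\epsilon\to0$.
\end{proof}

The next lemma lets us iterate (B) while keeping control of $E$.

\begin{lem}\label{Lstep}
Let $0<\tau\leq1/(2C_0)$, and let $\varphi\in\cH'$ with $\AM(\varphi)=0$. Then $\psi=J_\tau\varphi$ belongs to $\cH'$ and solves \eqref{step}. Moreover $\AM(\psi)=0$ and $E(\psi)\leq e^{2C_0\tau}E(\varphi)$.
\end{lem}

\begin{proof}
Suppose first that $\psi\in\cH'$ is any solution of \eqref{step}. Then $\AM(\psi)=0$ by \eqref{G1}. Parts (b) and (c) of Lemma \ref{LE} give $E(\varphi)\geq(1-C_0\tau)E(\psi)$, which implies the bound on $E(\psi)$. For $w\in\cH$, \eqref{G3} and \eqref{G4} give
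\begin{align*}
K(w)+\frac{d(w,\varphi)^2}{2\tau}&\geq K(\psi)-(S_\psi,\ell_\psi w)_\psi+\frac{\|\ell_\psi w+\tau S_\psi\|_\psi^2}{2\tau}\\
&\geq K(\psi)+\frac{d(\psi,\varphi)^2}{2\tau}.
\end{align*}
By approximation this holds for all $w\in\cE^2$, so $\psi=J_\tau\varphi$.

It remains to find a solution. Take smooth $\varphi_j\to\varphi$ in $C^4$, bounded in $C^{4,1/2}$ and with $\AM(\varphi_j)=0$, and let $\psi_j$ be given by (B). By the first paragraph the $\psi_j$ lie in a fixed $\cH_\Lambda$, so they are uniformly bounded. By \eqref{G0} and \eqref{step}, so are the functions $S_{\psi_j}$. Apply (C) with $q$ large, and then Schauder estimates to the differentiated Monge--Amp\`ere equation. This bounds $\psi_j$ in some $C^{3,\alpha}$, with uniformly positive metrics. By (A) and \eqref{step} the $S_{\psi_j}$ are then uniformly Lipschitz, and Schauder estimates bound $\psi_j$ in $C^{4,1/2}$. A subsequence converges in $C^4$ to a solution of \eqref{step}.
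\end{proof}

We now show that the velocity of a geodesic with endpoints in $\cH_\Lambda$ cannot be large on a small set only.

\begin{lem}\label{Lpeak}
Let $0<\gamma<1/n$. There is $C=C(M,\omega,\theta,A,\Lambda,\gamma)$ such that, for all $\psi,\varphi\in\cH_\Lambda$ and $a\geq0$,
\[
\|\ell_\psi\varphi\|_{L^\infty}\leq a+C\,\mu_\psi\big(|\ell_\psi\varphi|\geq a\big)^\gamma .
\]
\end{lem}

\begin{proof}
Put $\ell=\ell_\psi\varphi$ and $Z=\{\ell\geq a\}$, a compact set. It is enough to prove $\sup\ell\leq a+C\mu_\psi(Z)^\gamma$. Indeed, by \eqref{G2} the corresponding bound for $-\ell$ is the same statement with $\psi$ and $\varphi$ interchanged.

Let $e^F$ be the density of $\mu_\psi$, and define $q>1$ by $1/q=n\gamma+(1-n\gamma)/(1+\theta)$. H\"older's inequality and Lemma \ref{LE}(a) give
\[
\|\mathbf 1_Ze^F\|_{L^q}\leq C\mu_\psi(Z)^{n\gamma}.
\]
Choose a smooth function $G>\mathbf 1_Ze^F$, and put $\delta=\|G\|_{L^q}^{1/n}$. We will show that $\sup\ell\leq a+C\delta$. This suffices, since $\|G\|_{L^q}$ can be taken arbitrarily close to $\|\mathbf 1_Ze^F\|_{L^q}$. As $\ell$ is uniformly bounded by \eqref{G0}, we may assume $\delta<1$.

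Let $w\in\cH$ solve
\[
\omega_w^n=(\delta^{-n}G+b)\,\omega^n,\qquad\sup w=0,
\]
where $b=1-\delta^{-n}\|G\|_{L^1}\in[0,1]$. The density has $L^q$ norm at most $2$, so $|w|\leq C$ by (D). Hence $\chi=(1-\delta)\varphi+\delta w$ satisfies $|\chi-\varphi|\leq C_1\delta$.

Let $m$ be the maximum of $\chi-\psi$, attained at $x_0$. At $x_0$ we have $\omega_\psi\geq\omega_\chi\geq\delta\omega_w$, so $e^F\geq G$ there. Thus $x_0\notin Z$, that is, $\ell(x_0)<a$.

On the other hand, the path $t\mapsto\chi-m+t(m-C_1\delta)$ is a subgeodesic. It lies below $\psi$ at $t=0$ and below $\varphi$ at $t=1$, so it lies below the geodesic. The two agree at $(x_0,0)$, and therefore $\ell(x_0)\geq m-C_1\delta$. We conclude that
\[
\ell\leq\varphi-\psi\leq m+C_1\delta\leq a+2C_1\delta .\qedhere
\]
\end{proof}

The following proposition gives the gain of integrability on which both theorems rest.

\begin{prop}\label{P}
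Let $0<\beta\leq1$, and let $\psi\in\cH_\Lambda$ satisfy $\cC(\psi)\leq N$. Suppose that for every $h\in(0,1]$ there are $\varphi_h\in\cH_\Lambda$ and $\lambda_h\in\mathbb R$ with
\[
|\lambda_h|\leq N/h,\qquad \|S_\psi-\lambda_h\,\ell_\psi\varphi_h\|_\psi^2\leq Nh^\beta .
\]
Then for $1\leq q<n(2+\beta)/(n-\beta)$ we have
\[
\|S_\psi\|_{L^q(\mu_\psi)}\leq C(M,\omega,\theta,A,\Lambda,N,\beta,q).
\]
In particular, if $n=3$ and $\beta>1/2$, this holds for some $q>3$.
\end{prop}

\begin{proof}
Choose $\gamma<1/n$ so that $q<q_0:=(2+\beta)/(1-\beta\gamma)$. Write $S=S_\psi$, $\mu=\mu_\psi$ and $f_h=\lambda_h\ell_\psi\varphi_h$. By Lemma \ref{Lpeak},
\begin{equation}\label{peak}
\|f_h\|_{L^\infty}\leq a+C_2h^{-1}\mu(|f_h|\geq a)^\gamma\qquad(a\geq0).
\end{equation}
For integers $j\geq-1$ set
\[
a_j=4^ja_0,\qquad h_j=4^{-j(1+2\gamma)/(1-\beta\gamma)},\qquad b_j=Nh_j^\beta a_j^{-2}=Na_0^{-2}\,4^{-jq_0}.
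\]
Since $h_ja_j=a_0\,4^{-j\gamma q_0}$, we can fix $a_0$, depending only on $C_2,N,\beta,\gamma$, so large that
\begin{equation}\label{choice}
C_2(2b_{j-1})^\gamma\leq h_ja_j\qquad\text{for all }j\geq0 .
\end{equation}

We claim that $\mu(|S|\geq a_j)\leq b_{j-1}$ for all $j\geq0$. For $j=0$ this follows from Chebyshev's inequality. Assume it for $j$, and let $f=f_{h_j}$. Chebyshev's inequality also gives $\mu(|S-f|\geq a_j)\leq b_j$. Hence
\[
\mu(|f|\geq2a_j)\leq b_{j-1}+b_j\leq2b_{j-1}.
\]
By \eqref{peak} with $a=2a_j$ and by \eqref{choice}, we get $|f|\leq3a_j$ everywhere. Therefore
\[
\mu(|S|\geq4a_j)\leq\mu(|S-f|\geq a_j)\leq b_j,
\]
which is the claim for $j+1$. Thus $\mu(|S|\geq a_j)\leq Ca_j^{-q_0}$ for all $j\geq 0$, and this bounds $S$ in $L^q(\mu)$.
\end{proof}

With these preparations we can prove the main theorem.

\begin{proof}[Proof of Theorem \ref{T1}]
We prove (ii) first. Take $\theta<\min\{1/4,\,p-1\}$, and add a constant to $\varphi_0$ so that $\AM(\varphi_0)=0$.

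\emph{Step 1: the discrete flow.} Approximate $f_0$ in $L^p$ by smooth positive probability densities. By (D) we obtain $\psi_0^m\in\cH$ with $\AM(\psi^m_0)=0$ and bounded $E(\psi_0^m)$, converging uniformly to $\varphi_0$. Take $\tau_m\to0$ and set $\psi_k^m=(J_{\tau_m})^k\psi_0^m$. The maps $J_\tau$ are $1$-Lipschitz, so \eqref{weak} gives
\begin{equation}\label{conv}
d\big(\psi^m_{k_m},\varphi(t)\big)\to0\qquad\text{whenever }k_m\tau_m\to t>0 .
\end{equation}
We now take $m$ large and drop it from $\psi_k^m$ and $\tau_m$. By Lemma \ref{Lstep}, all $\psi_k$ with $k\tau\leq T+3$ lie in one set $\cH_\Lambda$, where $\Lambda$ depends only on $M,\omega,p,\|f_0\|_{L^p}$ and $T$.

Write $S_k=S_{\psi_k}$ and $\cC_k=\cC(\psi_k)$. From \eqref{step}, \eqref{G1} and \eqref{G3} we have, for $k\geq1$,
\begin{equation}\label{diss}
d(\psi_{k-1},\psi_k)=\tau\,\cC_k^{1/2},\qquad K(\psi_{k-1})-K(\psi_k)\geq\tau\,\cC_k .
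\end{equation}
For $j\geq1$ put
\[
f=\frac{\ell_{\psi_k}\psi_{k+j}}{j\tau},\qquad \overline\cC=\frac1j\sum_{i=1}^j\cC_{k+i}.
\]
The triangle inequality, \eqref{diss} and the Cauchy--Schwarz inequality give $\|f\|_{\psi_k}^2\leq\overline\cC$. By \eqref{G3} and \eqref{diss},
\[
(S_k,f)_{\psi_k}\geq\frac{K(\psi_k)-K(\psi_{k+j})}{j\tau}\geq\overline\cC .
\]
Hence $\|S_k-f\|_{\psi_k}^2\leq\cC_k-\overline\cC$. The case $j=1$ shows that $\cC_k$ is nonincreasing in $k$. It follows that
\begin{equation}\label{forward}
\Big\|S_k-\frac{\ell_{\psi_k}\psi_{k+j}}{j\tau}\Big\|_{\psi_k}^2\leq\cC_k-\cC_{k+j}.
\end{equation}
Summing \eqref{diss} and using Lemma \ref{LE}(a), we also get $k\tau\,\cC_k\leq C$ for $k\tau\leq T+3$.

\emph{Step 2: the exceptional times.} The functions $e_m(t)=\cC_{\lceil t/\tau\rceil}$ are nonincreasing on $(0,T+2]$ and satisfy $e_m(t)\leq C/t$. By Helly's theorem we may assume that they converge at every point to a nonincreasing function $e$.

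Choose $t_0>0$ with $t_0^\beta\leq\varepsilon/2$. For $N>0$, let $Z_N$ be the set of $t\in[t_0,T]$ such that
\[
e(t)-e(t+h)>Nh^\beta\qquad\text{for some }h\in(0,2].
\]
By the Vitali covering lemma there are countably many disjoint intervals $[t_i,t_i+h_i]$ of this kind whose fivefold enlargements cover $Z_N$. Since $e$ is monotone,
\[
\sum_i(5h_i)^\beta\leq\frac{5e(t_0)}{N}\leq\frac{C}{t_0N}.
\]
Fix $N$ so that the right side is at most $\varepsilon/2$. The intervals $I_i$ of the theorem are these enlargements together with $[0,t_0]$.

\emph{Step 3: the estimate at the other times.} Let $t\in[t_0,T]\setminus Z_N$ and $k_0=\lceil t/\tau\rceil$. Among the integers $i$ with $0\leq i\tau\leq2$, choose one that minimizes
\[
\cC_{k_0+i}+2N(i\tau)^\beta,
\]
and put $k=k_0+i$. Comparison with $i=0$ gives
\[
2N(i\tau)^\beta\leq e_m(t)-e_m(t+i\tau).
\]
We claim that $i\tau\to0$ as $m\to\infty$. Otherwise $i\tau\to h_*>0$ along a subsequence. For $\eta>0$ and $h=\min\{2,h_*+\eta\}$, monotonicity of $e_m$ would then give
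\[
2Nh_*^\beta\leq e(t)-e(t+h)\leq Nh^\beta,
\]
which is false for small $\eta$. Thus $k\tau\to t$. For large $m$, minimality and the subadditivity of $x\mapsto x^\beta$ give
\begin{equation}\label{good}
\cC_k-\cC_{k+j}\leq2N(j\tau)^\beta\qquad\text{whenever }0<j\tau\leq1 .
\end{equation}

We check the hypotheses of Proposition \ref{P} for $\psi=\psi_k$. We know that $\cC_k\leq C/t_0$. For $\tau\leq h\leq1$, take $j=\lfloor h/\tau\rfloor$, $\varphi_h=\psi_{k+j}$ and $\lambda_h=1/(j\tau)\leq2/h$. The required inequality follows from \eqref{forward} and \eqref{good}. For $h<\tau$, take $\varphi_h=\psi_{k-1}$ and $\lambda_h=-1/\tau$. Then $S_k=\lambda_h\ell_{\psi_k}\varphi_h$ exactly, by \eqref{step}.

So $S_k$ is bounded in $L^q(\mu_{\psi_k})$ for some $q>3$, uniformly in $m$ and $t$. By (C) and Lemma \ref{LE}(a), the $\psi_k$ are bounded in $C^{2,\alpha}$ and their metrics are uniformly equivalent to $\omega$. A subsequence converges in $C^2$, and the limit is $\varphi(t)$ by \eqref{conv}. This proves (ii).

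\emph{Step 4: proof of} (i). Let $\mathcal G$ be the set of $t>0$ such that $\varphi(t)\in C^2$ and $\omega_{\varphi(t)}>0$. Since $T$ and $\varepsilon$ are arbitrary in (ii), the complement of $\mathcal G$ has zero $\beta$-dimensional Hausdorff measure for every $\beta\in(1/2,1]$.

Let $t\in\mathcal G$. By \cite[Theorem 1.5]{HZ}, a potential whose K\"ahler form is continuous and positive is the initial value of a Calabi flow. More precisely, there is a smooth solution $\tilde\varphi$ on some $M\times(0,\delta)$ with $\tilde\varphi(s)\to\varphi(t)$ uniformly as $s\to0$. For each $s'\in(0,\delta)$, the path $\tilde\varphi(s'+\cdot)$ is the weak flow of $\tilde\varphi(s')$. Letting $s'\to0$ and using that the weak flow is $1$-Lipschitz, we get $\varphi(t+s)=\tilde\varphi(s)$ for $0<s<\delta$.

Let $\Sigma$ be the set of positive times having no neighborhood on which $\varphi$ is a smooth solution. It is relatively closed. We have just seen that each point of $\Sigma\cap\mathcal G$ is the left endpoint of a component of $(0,\infty)\setminus\Sigma$. Hence $\Sigma\cap\mathcal G$ is countable, and $\Sigma$ has Hausdorff dimension at most $1/2$.
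\end{proof}

The assumption $n=3$ was used only to make the exponent in Proposition \ref{P} larger than $n$. In general this requires $\beta>(n-2)/2$. For $n\geq4$, even $\beta=1$ gives only $q<3n/(n-1)\leq n$, and the argument does not yield smoothness.

\section{Extension for H\"older continuous energy}
Here we apply Proposition \ref{P} to a smooth solution, using geodesics that point to earlier times. Along such a solution we have the standard identities
\[
\frac{d}{dt}K=-\cC,\qquad \frac{d}{dt}\cC=-2\|\mathcal DR_\varphi\|_\varphi^2,
\]
where $\mathcal DR$ is the $(2,0)$ part of the Hessian of $R$. In particular $\|\mathcal DR_\varphi\|_\varphi$ is always square integrable in time.

\begin{theo}\label{T2}
Let $\varphi(t)$, $0\leq t<T<\infty$, be a smooth Calabi flow on a compact K\"ahler threefold. Suppose that for some $\beta\in(1/2,1]$ and $N>0$,
\begin{equation}\label{holder}
\cC(\varphi(s))-\cC(\varphi(t))\leq N(t-s)^\beta\qquad(0\leq s<t<T).
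\end{equation}
Then the flow extends smoothly past $T$. In particular it extends if
\[
\int_0^T\|\mathcal DR_\varphi\|_\varphi^{\nu}\,dt<\infty\qquad\text{for some }\nu>4 .
\]
\end{theo}

\begin{proof}
The last assertion follows from the first by H\"older's inequality, with $\beta=1-2/\nu$. We may assume $\AM(\varphi(0))=0$, a condition which the flow preserves. By Lemma \ref{LE}(b) we have $E(\varphi(t))\leq e^{C_0t}E(\varphi(0))$, so the whole flow lies in one set $\cH_\Lambda$.

Fix $t\in[T/2,T)$ and write $\psi=\varphi(t)$. For $0<h\leq T/2$ put
\[
g_h=-h^{-1}\ell_\psi\varphi(t-h).
\]
We compare $g_h$ with $g_{h/2}$. Let $\psi_1=\varphi(t-h)$, $\psi_2=\varphi(t-h/2)$ and $x_i=\ell_\psi\psi_i$. By the parallelogram law, \eqref{G1} and \eqref{G4},
\begin{align*}
h^2\|g_h-g_{h/2}\|_\psi^2&=\|x_1-2x_2\|_\psi^2=2\|x_1-x_2\|_\psi^2+2\|x_2\|_\psi^2-\|x_1\|_\psi^2\\
&\leq2d(\psi_1,\psi_2)^2+2d(\psi_2,\psi)^2-d(\psi_1,\psi)^2 .
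\end{align*}
The speed of the flow is $\cC^{1/2}$, which is nonincreasing. So the first two terms on the last line add up to at most $h^2\cC(\psi_1)$. By \eqref{G3},
\[
\cC(\psi_1)^{1/2}\,d(\psi_1,\psi)\geq K(\psi_1)-K(\psi)\geq h\,\cC(\psi),
\]
and hence
\[
d(\psi_1,\psi)^2\geq2h\,\cC(\psi_1)^{1/2}d(\psi_1,\psi)-h^2\cC(\psi_1)\geq2h^2\cC(\psi)-h^2\cC(\psi_1).
\]
Together with \eqref{holder}, these estimates give
\begin{equation}\label{dyadic}
\|g_h-g_{h/2}\|_\psi^2\leq2\big(\cC(\psi_1)-\cC(\psi)\big)\leq2Nh^\beta .
\end{equation}

By \eqref{G0} we have $g_h\geq h^{-1}(\varphi(t)-\varphi(t-h))$, and the right side converges uniformly to $S_\psi$ as $h\to0$. Both $g_h$ and $S_\psi$ have mean zero, so $g_h\to S_\psi$ in $L^1(\mu_\psi)$. Summing the square roots of \eqref{dyadic} over $h,h/2,h/4,\dots$ now gives
\[
\|S_\psi-g_h\|_\psi^2\leq Ch^\beta,
\]
with $C$ independent of $t$.

Put $\delta=\min\{1,T/2\}$ and apply Proposition \ref{P} with $\varphi_h=\varphi(t-\delta h)$ and $\lambda_h=-1/(\delta h)$. We obtain some $q>3$ such that
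\[
\sup_{0\leq t<T}\|R_{\varphi(t)}\|_{L^q(\mu_{\varphi(t)})}<\infty .
\]
By \cite[Theorem 1.2]{LZZ}, a Calabi flow satisfying such a bound with $q>n$ extends past $T$.
\end{proof}

\end{document}
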